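\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[toc,title]{appendix}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\tr}{\operatorname{Tr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\av}[1]{\langle #1\rangle}

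\begin{document}

\title{Universality of eigenvalue condition numbers for real,\\ complex symmetric and self-dual elliptic matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider $N\times N$ elliptic random matrices with correlation parameter $\tau$ in three symmetry classes: real, complex symmetric (AI$^\dagger$) and complex self-dual (AII$^\dagger$). Near a point of the bulk, taken on the real axis for real matrices, we prove that the eigenvalue condition numbers and all off-diagonal eigenvector overlaps converge, jointly with the eigenvalues, to a limit that depends only on the symmetry class. Only the covariance of the entries is prescribed, discrete distributions are allowed, and the asymmetry may be as small as $1-\tau=N^{-1+\varepsilon}$. The limit is described by an infinite pencil $\Sigma-\zeta G$, where $\Sigma$ is a hard-edge point process and $G$ is an independent Gaussian matrix. It follows that the bulk laws found for Gaussian entries by Fyodorov and Tarnowski and by Akemann, Fyodorov and Savin are universal. We also obtain the corresponding law in the self-dual class. The proof rests on two loop equations, and it needs neither a formula for the eigenvalue density nor a Gaussian component in the entries.
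\end{abstract}

\begin{small}
\textbf{Keywords:} eigenvalue condition numbers, eigenvector overlaps, elliptic matrices, universality

\textit{Mathematics Subject Classification:} 60B20
\end{small}

\section{Introduction}

Let $\lambda_i$ be a simple eigenvalue of a matrix $X$, with right and left eigenvectors normalized by $\mathbf l_i^*\mathbf r_i=1$. To first order, a perturbation of norm $\epsilon$ can move $\lambda_i$ by as much as $\epsilon\kappa_i$, where the condition number $\kappa_i$ is the norm of the spectral projection $\Pi_i=\mathbf r_i\mathbf l_i^*$. The numbers $\kappa_i^2$ form the diagonal of the overlap matrix $O_{ij}=\tr\Pi_i\Pi_j^*$, which measures how far the eigenvectors are from being orthogonal. The same matrix governs transient growth in linear dynamics and excess noise in open cavities.

The statistical study of overlaps goes back to Chalker and Mehlig \cite{CM}, who found their means in the complex Ginibre ensemble. Bourgade and Dubach \cite{BD} and Fyodorov \cite{F} showed that $O_{ii}/N$ has an inverse gamma limit in the bulk, with a density decaying like $t^{-3}$. For real eigenvalues of real Ginibre matrices the decay is $t^{-2}$ \cite{F}. Fyodorov and Tarnowski \cite{FT} then asked how conditioning depends on the amount of asymmetry. They solved the real Gaussian elliptic ensemble, in which $X_{ab}$ and $X_{ba}$ have correlation $\tau$. For fixed $\tau<1$ they recovered the Ginibre law up to scale, and they found a new law when $N(1-\tau)$ stays bounded. They also noted that the inverse gamma law might be universal. Mean overlaps of complex eigenvalues in the Gaussian elliptic ensembles were later computed in \cite{CFW}.

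For non-Gaussian matrices the literature concentrates on independent entries. In that case local eigenvalue statistics are universal \cite{TV,MO}, and the overlaps have the expected size \cite{CEHS,EJ}. The result closest to ours is due to Osman \cite{O}. He proved that the joint law of one eigenvalue and its diagonal overlap is universal, in the bulk and at the edge, for complex matrices and for real eigenvalues of real matrices. His proof applies the partial Schur decomposition to matrices with a Ginibre component, and then removes this component by moment matching.

Two situations of interest lie outside that framework. The first is $\tau\to1$, where a Ginibre component must be very small. (For eigenvalues of complex matrices with smooth entries and $N(1-\tau)=O(1)$, see \cite{Ow}.) The second is symmetry under transposition, which excludes a Ginibre component altogether. Complex symmetric and complex self-dual matrices, the classes AI$^\dagger$ and AII$^\dagger$, model open systems with reciprocity, and they represent the two non-Ginibre classes in the classification proposed in \cite{HKKU}. Akemann, Fyodorov and Savin \cite{AFS} computed the law of $O_{ii}$ for Gaussian complex symmetric matrices and conjectured its universality, supported by simulations with Bernoulli entries. Chen, Xiao and Ryu \cite{CXR} derived mean overlaps in both classes by the replica method and gave numerical evidence that they are universal.

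In this paper we prove bulk universality in both situations, for the joint law of the whole local overlap matrix. We use the following three real vector spaces $\cL$ of $N\times N$ matrices:
\[
\text{(R)}\ \ X=\overline X,\qquad \text{(S)}\ \ X=X^T,\qquad
\text{(D)}\ \ X=JX^TJ^{-1},\quad J=\bigoplus\begin{pmatrix}0&1\\-1&0\end{pmatrix}.
\]
Put $d=1$ in classes (R) and (S), and $d=2$ in class (D). Write $N=dn$ and divide the indices into $n$ consecutive \emph{blocks} of size $d$. We write $a\sim b$ if $a$ and $b$ lie in the same block.

A random matrix $X\in\cL$ is \emph{elliptic with parameter} $\tau\in[0,1)$ if the following holds. The pairs of $d\times d$ submatrices $(X_{[\alpha\alpha']},X_{[\alpha'\alpha]})$, $1\le\alpha\le\alpha'\le n$, are independent and centred; we call them \emph{block pairs}. For every $p$ we have $\E|\sqrt NX_{ab}|^p\le C_p$. Finally,
\begin{equation}\label{cov}
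\E X_{ab}\overline{X_{a'b'}}=\frac{\delta_{aa'}\delta_{bb'}}N,\qquad
\E X_{ab}X_{b'a'}=\tau\,\frac{\delta_{aa'}\delta_{bb'}}N
\qquad\text{whenever } a'\sim a\not\sim b\sim b' .
\end{equation}
An example is the Gaussian density proportional to $\exp[-\frac{N}{2(1-\tau^2)}\Re\tr(XX^*-\tau X^2)]$ on $\cL$. Up to scale, it is the ensemble of \cite{FT} in class (R), and that of \cite{AFS} in class (S) with $\tau=0$.

\section{Statement of the main results}

The parameter $\tau$ and the reference point $z_0$ may depend on $N$. Set
\[
\gamma=1-\tau^2,\qquad M=N\gamma,\qquad g_*(z)=-\frac{\bar z-\tau z}{\gamma},\qquad
v_*^2=1-|g_*(z_0)|^2=1-\frac{(\Re z_0)^2}{(1+\tau)^2}-\frac{(\Im z_0)^2}{(1-\tau)^2}.
\]
Throughout we assume, for some fixed $c_0>0$, that
\begin{equation}\label{regime}
M\ge N^{c_0},\qquad v_*^2\ge c_0,\qquad\text{and}\quad z_0\in\mathbb R\ \text{ in class (R)}.
\end{equation}
The local coordinate $\zeta$ is defined by $z(\zeta)=z_0+\zeta\sqrt{\gamma/N}$.

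In class (D) the matrix $(X-z)J$ is antisymmetric, so algebraic and geometric multiplicities are even. In every class we call an eigenvalue \emph{simple} if its algebraic multiplicity is $d$. For simple eigenvalues with spectral projections $\Pi_i$ we put $O_{ij}=d^{-1}\tr\Pi_i\Pi_j^*$. Singular values of self-dual matrices come in pairs, so $O_{ii}=\|\Pi_i\|^2=\kappa_i^2$ in all cases.

A \emph{configuration} is a locally finite set of points $\zeta_i\in\mathbb C$, together with marks $o_{ij}\in\mathbb C$. A sequence of configurations converges if, in every disc whose boundary avoids the limiting points, the points are eventually simple and can be matched with the limiting points so that all positions and marks converge. Random configurations \emph{converge in law} if this happens almost surely under some coupling.

We now describe the limit. A \emph{standard Gaussian} matrix $G\in\cL$ has density proportional to $e^{-\tr GG^*/2}$. These laws are consistent as $n$ grows, so there is an infinite matrix $G$ whose corners $G_n$ of size $dn$ are standard Gaussian. The distinct squared singular values of $\sqrt N G_n$ have the Laguerre density, proportional to
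\begin{equation}\label{laguerre}
\prod_i x_i^{-\nu/2}e^{-x_i/2n}\prod_{i<j}|x_i-x_j|^\beta,\qquad
(\beta,\nu)=(1,1),\ (1,0),\ (4,0)\ \text{ in (R), (S), (D)}.
\end{equation}
As $n\to\infty$ the smallest of them converge in law to the hard-edge process $s_1^2<s_2^2<\cdots$ \cite{RR}. Take this process independent of $G$, and let $\Sigma_n$ be the diagonal matrix with entries $s_1,\dots,s_n$, each repeated $d$ times. The configuration of the pencil $\Sigma_n-\zeta G_n$ consists of the zeros $\zeta_i$ of its determinant and the marks $o_{ij}=d^{-1}\tr P_iP_j^*$, where $P_i$ is the residue of $(\Sigma_n-\zeta G_n)^{-1}$ at $\zeta_i$.

\begin{theorem}\label{main}
In each of the three classes, the configuration of $\Sigma_n-\zeta G_n$ converges in law to a configuration $\cZ=(\zeta_i,o_{ij})$. For every sequence of elliptic matrices of that class satisfying \eqref{regime},
\[
\left(\sqrt{\frac N{1-\tau^2}}\,(\lambda_i-z_0),\ \ \frac{O_{ij}}{N(1-\tau^2)v_*^2}\right)\ \longrightarrow\ \cZ\qquad\text{in law}.
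\]
In class (R), an eigenvalue is eventually real if and only if its limit $\zeta_i$ is real.
\end{theorem}

Thus the distribution of the entries plays no role, while $\tau$ and $z_0$ only fix the units. The law of a single condition number is explicit.

\begin{corollary}[joint density]\label{jdf}
The points $(\zeta_i,o_{ii})$ have mean measure $\cP(t)\,d\zeta\,dt$, where
\[
\cP(t)=\frac{e^{-1/2t}}{2\sqrt{2\pi}\,t^2}\ \ \text{in (R)},\qquad
\cP(t)=\frac{e^{-1/2t}}{4\pi t^3}\ \ \text{in (S)},\qquad
\cP(t)=\frac{e^{-1/t}}{2\pi t^3}\ \ \text{in (D)}.
\]
In class (R) only real $\zeta_i$ are counted and $d\zeta$ is length. In the other classes $d\zeta$ is area.
\end{corollary}

In the variables $\sqrt N\lambda_i$ and $O_{ii}/N$, the first formula is the bulk density of \cite{FT}. The second is the bulk law of \cite{AFS}. The third has the mean predicted in \cite{CXR}. In the two complex classes the local statement also determines the conditioning of the spectrum as a whole.

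\begin{corollary}[a typical eigenvalue]\label{global}
In classes (S) and (D), suppose that $M\ge N^{c_0}$. Then the measure $\E\, n^{-1}\sum_i\delta_{(g_*(\lambda_i),\,\kappa_i^2/M)}$, summed over simple eigenvalues, converges weakly to the law of $(\mathsf g,(1-|\mathsf g|^2)t)$. Here $\mathsf g$ is uniform in the unit disc, and $t$ is independent of $\mathsf g$ with density $\pi d\,\cP(t)$.
\end{corollary}

\begin{remark}
Some growth of $M$ is necessary, because $O_{ii}\ge1$ while $o_{ii}$ can be arbitrarily small. We do not treat the range $M=N^{o(1)}$, nor the edge of the spectrum. We also do not assert that the means of the overlaps converge; for discrete entries, multiple eigenvalues can occur with positive probability.
\end{remark}

\section{Derivation of the main results}

We encode eigenvalues and overlaps in one entire function. Two loop equations then show that its law hardly changes if the identity matrix that multiplies $\zeta$ in $X-z(\zeta)$ is replaced by an independent Gaussian matrix. After this replacement only the singular values of $X-z_0$ matter, and the first loop equation determines their limit.

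Several ingredients are borrowed. Overlaps were extracted from regularized Hermitizations in \cite{Jetal,Betal}, and microscopic limits of characteristic polynomials as random entire functions appear in \cite{CNN}. The cumulant expansion is that of \cite{KKP}, and our sign-flip argument is a variant of the gain from unmatched indices in \cite{CESX}. The principle that microscopic loop equations identify a limit is due to Bourgade and Huang \cite{BH}, who established it for the Hermitian bulk and soft edge.

\subsection{Ratio of determinants}

Let $\chi(\zeta)=\sqrt M g_*(z_0)\zeta+\tau\zeta^2/2$, and let $\Sigma$ be a finite diagonal matrix. Define
\begin{align*}
\cD_N(\zeta,\omega,u)&=e^{\chi(\zeta)+\overline{\chi(\omega)}}\,
\frac{\det[(X-z(\zeta))(X-z(\omega))^*+u(Nv_*)^{-2}]}{\det[(X-z_0)(X-z_0)^*+(Nv_*)^{-2}]},\\
\cD^\Sigma(\zeta,\omega,u)&=\frac{\det[(\Sigma-\zeta G)(\Sigma-\omega G)^*+u]}{\det[\Sigma^2+1]},
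\end{align*}
where $G$ is standard Gaussian and independent of $\Sigma$. Both are entire functions of $(\zeta,\bar\omega,u)$. We use the topology of locally uniform convergence.

\begin{theorem}\label{det}
The functions $\cD^{\Sigma_n}$ converge in probability to a function $\cD$. Almost surely $\cD(0,0,0)>0$, and every zero of $\cD(\cdot,0,0)$ has multiplicity exactly $d$. Under \eqref{regime}, $\cD_N\to\cD$ in law.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}]
By Skorokhod's theorem we may assume that $\cD_N\to\cD$ almost surely. By Hurwitz's theorem, each zero $\zeta_i$ of $\cD(\cdot,0,0)$ attracts rescaled eigenvalues of total multiplicity $d$, that is, one simple eigenvalue. No other eigenvalues remain in a bounded set. In class (R) the spectrum is invariant under conjugation, so this eigenvalue is real exactly when $\zeta_i$ is real. Next,
\[
\frac{\partial_u\cD_N}{\cD_N}(\zeta,\omega,0)=(Nv_*)^{-2}\tr\big[(X-z(\zeta))^{-1}\big((X-z(\omega))^{-1}\big)^*\big].
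\]
The double residue of this function in $(\zeta,\bar\omega)$, at the points corresponding to $\lambda_i$ and $\lambda_j$, is $d\,O_{ij}/(Mv_*^2)$. Since $\cD(\zeta,\omega,0)$ is a constant multiple of $\cD(\zeta,0,0)\overline{\cD(\omega,0,0)}$, it does not vanish on a product of small circles around $\zeta_i$ and $\zeta_j$. Hence the residues converge to those of $\partial_u\cD/\cD$. The same argument applies to $\cD^{\Sigma_n}$ and gives the same limit.
\end{proof}

\subsection{Integration by parts}

We write $\av{\cdot}=N^{-1}\tr$. The notation $Z\prec\delta$, or $Z=O_\prec(\delta)$, means that $\|Z\|_{L^p}\le C_{p,\varepsilon}N^\varepsilon\delta$ for all $p$ and $\varepsilon>0$. An event has \emph{overwhelming probability} if its complement has probability $O(N^{-D})$ for all $D$. All bounds are uniform in the matrix indices, and over elliptic matrices with given constants $C_p$ and $c_0$.

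Let $G$ be standard Gaussian and independent of $X$. A \emph{family} is a bounded number of matrices
\[
Y_k=X-z_k-w_kG,\qquad |z_k-z_0|\le C\sqrt{\gamma/N},\quad |w_k|\le C/N .
\]
In class (R) we require an involution $k\mapsto k^\flat$ with $Y_{k^\flat}=\overline{Y_k}$. This can always be arranged by adding the conjugates. In the other classes $k^\flat=k$. Note that $g_*(z_k)=g_*(z_0)+O(M^{-1/2})$.

For a member $Y$ of a family and $\eta>0$, put $H=(Y^*Y+\eta^2)^{-1}$, $\tilde H=(YY^*+\eta^2)^{-1}$ and $\cR=HY^*$. Let $\sigma_+=e_1e_2^T$ and $\sigma_-=e_2e_1^T$ act on the first factor of $\mathbb C^2\otimes\mathbb C^N$, and define
\[
\cH=\sigma_+\otimes Y+\sigma_-\otimes Y^*,\qquad
\cG=(\cH-i\eta)^{-1}=\begin{pmatrix}i\eta\tilde H&\cR^*\\ \cR&i\eta H\end{pmatrix},
\]
\[
L=\log\det(YY^*+\eta^2),\qquad g=\av{\cR},\qquad v=\eta\av H .
\]
A subscript $21$ denotes the lower left $N\times N$ corner, so that $\cR=\cG_{21}$. We have $|\cG|=\operatorname{diag}(\tilde H^{1/2},H^{1/2})$. For $\eta\le1$ the spectral theorem gives
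\begin{equation}\label{abs}
|\cG(\eta)|\le \sqrt2\Big(1+\int_\eta^1\Im\cG(\eta')\frac{d\eta'}{\eta'}\Big),\qquad
\sum_q|\cG_{pq}|^2=\frac{\Im \cG_{pp}}\eta .
\end{equation}
The following bounds are proved in Appendix \ref{app}.

\begin{lemma}\label{local}
Fix $\varepsilon,c>0$, and let $Y=X-z-wG$ be a member of a family. For $N^{-1+\varepsilon}\le\eta\le1$ we have $v\le2$ with overwhelming probability, and $g-g_*(z)\prec\eta/\gamma+(N\eta)^{-1/2}$. For $\eta\ge c/N$ all entries of $\cG$ and of $|\cG|$ are $O_\prec(1)$. The bound for $\cG$ persists if one block pair of $X$ is multiplied by $t$ and the supremum over $|t|\le1$ is taken.
\end{lemma}

From now on every $\eta$ is at least $c/N$. For a $2N\times2N$ matrix $\cK$ let $\cK^\flat=\Omega\cK^T\Omega^{-1}$, where $\Omega$ equals $1$, $(\sigma_++\sigma_-)\otimes1$ and $(\sigma_++\sigma_-)\otimes J$ in (R), (S) and (D). This involution reverses products, preserves traces and preserves the set $\{\sigma_+,\sigma_-\}$. In all three classes the symmetry reads $\cH_k^\flat=\cH_{k^\flat}$.

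We regard the $Y_k$ as independent variables, subject only to this constraint. Let $\partial_k[\cK]$ be the derivative, complex linear in $\cK$, that moves $\cH_k$ in the direction $\cK$ and $\cH_{k^\flat}$ in the direction $\cK^\flat$. If $k=k^\flat$ the two directions are added. Define
\[
(A_k)_{ab}=\partial_k[\sigma_+\otimes e_be_a^T],\qquad (B_k)_{ab}=\partial_k[\sigma_-\otimes e_be_a^T],\qquad A=\sum_kA_k,\quad B=\sum_kB_k .
\]
These derivatives commute. They act by the rules $\partial\cG=-\cG(\partial\cH)\cG$ and $\partial L=\tr\cG\,\partial\cH$. Gaussian integration by parts gives
\begin{equation}\label{gauss}
\E[G_{ab}\psi]=-\sum_k\bar w_k\,\E[(B_k)_{ab}\psi].
\end{equation}

We write $\psi=\mathcal O(\delta)$ if $\psi$ and its derivatives of each fixed order along the $(A_k)_{ab}$ and $(B_k)_{ab}$ are $O_\prec(\delta)$, also after taking the supremum over $t$ as in Lemma \ref{local}. If $\psi=\mathcal O(1)$ we call it \emph{tame}. Resolvent entries are tame, and so are functions of the $L_k$ that are bounded together with their derivatives. Products, averages and derivatives of tame functions are tame.

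A \emph{sign matrix} is a diagonal matrix $S$ with entries $\pm1$ that are constant on blocks. It acts on families by $Y_k\mapsto SY_kS$.

\begin{lemma}\label{ibp}
Let $\psi$ be tame, and suppose that every sign matrix $S$ transforms $\psi$ into $S_{aa}S_{bb}\psi$. Then
\begin{align*}
\E[(Y_k)_{ab}\psi]&=-z_k\delta_{ab}\E\psi+N^{-1}\E[(B+\tau A)_{ab}\psi]+O_\prec(N^{-2}+N^{-1}\mathbf 1_{a\sim b}),\\
\E[(Y_k^*)_{ab}\psi]&=-\bar z_k\delta_{ab}\E\psi+N^{-1}\E[(A+\tau B)_{ab}\psi]+O_\prec(N^{-2}+N^{-1}\mathbf 1_{a\sim b}).
\end{align*}
\end{lemma}

\begin{proof}
By \eqref{gauss} the term $w_kG$ contributes $O_\prec(N^{-2})$. Let $x_i$ be real coordinates of the block pair that contains $X_{ab}$. Taylor expansion gives
\[
\E[X_{ab}\psi]=\sum_i\E[X_{ab}x_i]\,\E\partial_i\psi+\frac12\sum_{i,j}\E[X_{ab}x_ix_j]\,\E\partial_i\partial_j\psi+O_\prec(N^{-2}).
\]
This settles the case $a\sim b$. Let $a\not\sim b$. By \eqref{cov} and the symmetry of the class, $\E[X_{ab}\cH_k]=N^{-1}(\cK+\cK^\flat)$ with $\cK=(\sigma_-+\tau\sigma_+)\otimes e_be_a^T$. So the first sum is the stated main term.

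It remains to show that $\phi=\partial_i\partial_j\psi$ has mean $O_\prec(N^{-1/2})$. Let $S$ be the sign matrix that flips only the block of $a$. Then $\phi$ is odd under $S$, and $SGS$ has the law of $G$. Therefore $2\E\phi=\E\phi(X,G)-\E\phi(SXS,G)$. Pass from $X$ to $SXS$ by changing the signs of $n-1$ block pairs, one at a time. Each intermediate matrix is elliptic. Each step preserves the first two moments, so by Taylor's formula it changes the expectation by $O_\prec(N^{-3/2})$. This proves the first identity. The second is its complex conjugate.
\end{proof}

\subsection{Loop equations}

Let $\psi$ be an $N\times N$ matrix of tame functions which every sign matrix transforms into $S\psi S$. For letters $C,C'\in\{A,B,B_k\}$ put
\[
\{1\}=\E\av\psi,\qquad \{C\}=N^{-2}\sum_{a,b}\E\,C_{ab}\psi_{ba},\qquad
\{CC'\}=N^{-3}\sum_{a,b,c}\E\,C_{ab}C'_{bc}\psi_{ca}.
\]
We also need the derivatives that generate column and row operations on the $Y_k^*$:
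\[
\cW_{ac}=\sum_{k,b}(Y_k^*)_{bc}(B_k)_{ab},\qquad \cW'_{ac}=\sum_{k,b}(Y_k^*)_{ab}(B_k)_{bc}.
\]
They move each $\cH_k$ in the direction $\cH_k\cU+\cU^\flat\cH_k$. Here $\cU=e_1e_1^T\otimes e_ce_a^T$ for $\cW_{ac}$, and $\cU^\flat=e_2e_2^T\otimes e_ce_a^T$ for $\cW'_{ac}$. Since $\cH\cG=1+i\eta\cG$, they act by
\begin{equation}\label{ward}
\cG\mapsto-\cU\cG-\cG\cU^\flat-i\eta\,\cG(\cU+\cU^\flat)\cG,\qquad
L\mapsto2\tr\cU+i\eta\tr\cG(\cU+\cU^\flat).
\end{equation}
The matrix $\cU$ has a single nonzero entry. If $a\not\sim c$, then in both cases $\tr\cU=0$, row $(2,c)$ of $\cU$ vanishes, and column $(1,a)$ of $\cU^\flat$ vanishes.

\begin{lemma}\label{master}
Let $\delta\ge1/N$. Suppose that $Y_j\psi=\Phi\,1+\mathcal O(\delta)$ entrywise, for some $j$ and some tame scalar $\Phi$. Suppose also that $\cW_{ac}\psi_{ca}$ and $\cW'_{ac}\psi_{ca}$ are $O_\prec(\delta+\mathbf 1_{a\sim c})$. Then
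\begin{align}
\{B\}&=\E\Phi+z_j\{1\}-\tau\{A\}+O_\prec(\delta),\label{m1}\\
\{1\}-z_j\{A\}+\tau\{AA\}-g_*(z_j)\{B\}&=-\gamma^{-1}\sum_k(\bar z_k-\bar z_j)\{B_k\}+O_\prec(\delta/\gamma).\label{m2}
\end{align}
\end{lemma}

\begin{proof}
Lemma \ref{ibp}, applied to $\av{Y_j\psi}$, gives \eqref{m1}. Next apply $A_{ab}$ or $B_{ab}$ to the entry $(b,a)$ of $Y_j\psi$, average over $a$ and $b$, and use Lemma \ref{ibp}. For $a\not\sim b$ we have $A_{ab}(Y_j)_{bc}=\delta_{ac}$ and $B_{ab}(Y_j)_{bc}=0$, while the pairs $a\sim b$ form a fraction $O(1/N)$ of all pairs. So, up to $O_\prec(\delta)$,
\[
\{AB\}+\tau\{AA\}=z_j\{A\}-\{1\},\qquad \{BB\}+\tau\{BA\}=z_j\{B\}.
\]
Averaging $\cW_{ac}\psi_{ca}$ and $\cW'_{ac}\psi_{ca}$ over $a$ and $c$ gives, with the same precision,
\[
\{BA\}+\tau\{BB\}=\sum_k\bar z_k\{B_k\},\qquad \{AB\}+\tau\{BB\}=\sum_k\bar z_k\{B_k\}.
\]
The last three of these four relations yield $\gamma\{AB\}=\sum_k\bar z_k\{B_k\}-\tau z_j\{B\}$. Substituting this in the first gives \eqref{m2}.
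\end{proof}

To evaluate $\{A\}$ and $\{AA\}$ we introduce some terminology. A \emph{chain of length $r$} is a product
\[
\cC=N^{1-r}\cG_1\sigma_\pm\cG_2\cdots\sigma_\pm\cG_r
\]
of resolvents of members of the family. A \emph{loop of length $r$} is a scalar $N^{-1}\tr\cC\sigma_\pm$. In particular, $g$ and $\bar g$ are loops of length one. Put
\[
\Theta(\eta)=\max_{i,j}N^{-2}\tr H_i(\eta)^{1/2}\tilde H_j(\eta)^{1/2}.
\]
Lemma \ref{local} gives $\Theta(\eta)\prec(N\eta)^{-1}$. If all spectral parameters are at least $\eta$, then $|\cG_i|^{1/2}\sigma_\pm|\cG_j|^{1/2}$ has Hilbert--Schmidt norm at most $N\Theta(\eta)^{1/2}$ and operator norm at most $1/\eta$. Consequently
\begin{equation}\label{loopbd}
|\text{loop of length }r\ge2|\le\Theta\,(N\eta)^{2-r},\qquad
|\text{entry of a chain of length }2|\le\Theta^{1/2}\max_{k,p}|\cG_k|_{pp}.
\end{equation}

Let $(\cA\psi)_{ab}=N^{-1}\sum_cA_{ac}\psi_{cb}$, so that $\{A\}=\E\av{\cA\psi}$ and $\{AA\}=\E\av{\cA^2\psi}$. Cut a chain $\cC$ at its $l$-th resolvent into two chains $\cC_l'$ and $\cC_l''$, both of which contain that resolvent. Differentiation gives
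\begin{equation}\label{split}
\cA\,\cC_{21}=-\sum_l\Big[\av{(\cC'_l)_{21}}\,(\cC''_l)_{21}\pm N^{-1}\big((\cC_l')^\flat\sigma_+^\flat\cC''_l\big)_{21}\Big],
\end{equation}
with the lower sign in class (D). The second term is again the corner of a chain. When $\cA$ differentiates a scalar factor that is a loop or an $L_k$, it opens this factor into chains and attaches them to $\cC$ through $N^{-1}\sigma_+$. Thus each application of $\cA$ raises the total length by one, and only the first term in \eqref{split} raises the number of loops.

The next lemma says that left and right singular vectors with small singular values are almost orthogonal. Put $\eta_0=M^{1/100}/N$.

\begin{lemma}\label{vertex}
$\E\Theta(\eta_0)\prec M^{-2/3}$.
\end{lemma}

\begin{proof}
Write $\Theta=\Theta(\eta_0)$. For $\eta,\eta'\in[\eta_0,1]$ let
\[
\psi=N^{-1}\big(\cG_i(\eta)\sigma_-\cG_j(\eta')\big)_{21},\qquad T=-\av\psi=N^{-2}\eta\eta'\tr H_i(\eta)\tilde H_j(\eta')\ge0 .
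\]
By \eqref{abs}, $\E\Theta\prec N^{-1}+\sup\E T$, where the supremum is over $i,j,\eta,\eta'$. Since $T\prec(N\max(\eta,\eta'))^{-1}$, it suffices to consider $\eta,\eta'\le M^{2/3}/N$.

We check the hypotheses of Lemma \ref{master} for $Y_i$, with $\Phi=0$ and $\delta=M^{1/3}/N$. By the second formula in \eqref{abs}, if $\|\cK\|\le1$ then
\[
\max(\eta,\eta')\,N^{-1}(\cG_i\cK\cG_j)_{pq}\prec N^{-1}\max(\eta,\eta')(\eta\eta')^{-1/2}\le\delta .
\]
The matrix $Y_i\psi=i\eta N^{-1}(\cG_i\sigma_-\cG_j)_{11}$ has entries of this form, and every term in its derivatives contains such a factor. Now apply \eqref{ward} to $\psi_{ca}$ with $a\not\sim c$. The terms with $\cU$ at the left end or $\cU^\flat$ at the right end vanish. The other terms without a factor $\eta$ or $\eta'$ are $O_\prec(1/N)$, and the remaining terms are covered by the last display. For $a\sim c$ all terms are $O_\prec(1)$.

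Write $g_i=g_i(\eta)$ and $g_j=g_j(\eta')$. By \eqref{split},
\[
\av{\cA\psi}=-(g_i+g_j)\av\psi+\cdots,\qquad \av{\cA^2\psi}=(g_i^2+g_ig_j+g_j^2)\av\psi+\cdots .
\]
The omitted terms are products of loops with lengths $(3)$, $(4)$, $(1,3)$ or $(2,2)$. By \eqref{loopbd}, each is at most $M^{-1/100}\Theta$ times a factor $O_\prec(1)$. Also $\{B_k\}\prec(\E\Theta)^{1/2}$ and $|z_k-z_i|\le C\gamma M^{-1/2}$. Inserting \eqref{m1} into \eqref{m2} we find
\[
\E[T\,\Gamma]\prec M^{-2/3}+M^{-1/100}\E\Theta+M^{-1/2}(\E\Theta)^{1/2},
\]
where
\[
\Gamma=1+z_i(g_i+g_j)+\tau(g_i^2+g_ig_j+g_j^2)-g_*(z_i)\big(z_i+\tau(g_i+g_j)\big).
\]
Since $z+\tau g_*(z)=-\overline{g_*(z)}$, we have
\begin{equation}\label{P}
1+zg_*(z)+\tau g_*(z)^2=1-|g_*(z)|^2 .
\end{equation}
Our spectral parameters lie between $\eta_0$ and $\gamma M^{-1/3}$. So Lemma \ref{local} and \eqref{P} give $\Gamma=v_*^2+o(1)$ with overwhelming probability. As $T\ge0$, the bound for $\E[T\Gamma]$ holds for $\E T$, and hence for $\E\Theta$. The terms with $\E\Theta$ can be absorbed on the left.
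\end{proof}

\begin{proposition}[loop equations]\label{loop}
Let $\Phi$ be a smooth function of finitely many variables $L_k(\eta)$. Assume that its partial derivatives of every positive order are bounded uniformly in $N$, and that $\Phi$ is tame. Let $\psi=\Phi\cR_j$ and $\xi_j=g_j-g_*(z_j)$. If all spectral parameters lie in $[c/N,\eta_0]$, then
\begin{align}
\{B\}&=v_*^2\,\E\Phi+O_\prec(M^{-5/16}),\label{l1}\\
v_*^2\,\E[\Phi\,\xi_j]&=-\gamma^{-1}\sum_k(\bar z_k-\bar z_j)\{B_k\}+O_\prec(M^{-5/8}).\label{l2}
\end{align}
\end{proposition}

\begin{proof}
For the moment we also allow $\Phi=\bar\xi_j$. We have $Y_j\cR_j=1+i\eta(\cG_j)_{11}$. Together with \eqref{ward}, this shows that Lemma \ref{master} applies with $\delta=\eta_0$. By \eqref{split}, $\av{\cA\psi}=-\Phi g_j^2$ and $\av{\cA^2\psi}=\Phi g_j^3$, up to terms that contain a loop of length at least two. Put $P=1+z_jg_j+\tau g_j^2$. Then
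\begin{equation}\label{pre}
\{B\}=\E[\Phi P]+\mathrm{err},\qquad
\E[\Phi\,\xi_jP]=-\gamma^{-1}\sum_k(\bar z_k-\bar z_j)\{B_k\}+\mathrm{err}.
\end{equation}
Here $\mathrm{err}\prec\E\Theta+M^{-99/100}$, with $\Theta$ evaluated at the smallest spectral parameter.

First take $\eta=\eta_0$ and $\Phi=\bar\xi_j$. Then $P=v_*^2+o(1)$ with overwhelming probability, and $\{B_k\}\prec(\E|\xi_j|^2+\E\Theta)^{1/2}$ by \eqref{loopbd}. The second identity in \eqref{pre} and Lemma \ref{vertex} give $\E|\xi_j(\eta_0)|^2\prec M^{-2/3}$.

For $c/N\le\eta\le\eta_0$ we have $\Theta(\eta)\le(\eta_0/\eta)^2\Theta(\eta_0)\le CM^{1/50}\Theta(\eta_0)$. Moreover, $-i\partial_\eta g_j$ is the trace of a chain of length two, so \eqref{loopbd} bounds it by $N\Theta^{1/2}$ times a factor $O_\prec(1)$. In this range, therefore,
\[
\E\Theta+\E|\xi_j|^2\prec M^{1/25-2/3}\le M^{-5/8}.
\]
By \eqref{P}, $P-v_*^2$ is $O(M^{-1/2})$ plus $\xi_j$ times a tame factor. Now \eqref{pre} gives both claims.
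\end{proof}

\subsection{Passage to a Gaussian pencil}

Let $\widehat\Sigma_N$ be the diagonal matrix of the singular values of $Nv_*(X-z_0)$, in increasing order. For $u>0$ put $\varphi_N(\zeta,u)=\log\cD_N(\zeta,\zeta,u)$ and $\widehat\varphi_N(\zeta,u)=\log\cD^{\widehat\Sigma_N}(\zeta,\zeta,u)$.

\begin{proposition}\label{pencil}
Let $F:\mathbb R^m\to\mathbb R$ have bounded derivatives of every positive order. Uniformly for $(\zeta_k,u_k)$ in compact subsets of $\mathbb C\times(0,\infty)$,
\[
\E F\big((\varphi_N(\zeta_k,u_k))_{k\le m}\big)-\E F\big((\widehat\varphi_N(\zeta_k,u_k))_{k\le m}\big)\prec M^{-1/8}.
\]
\end{proposition}

\begin{proof}
Add the point $(\zeta_{m+1},u_{m+1})=(0,1)$. For $0\le\theta\le\pi/2$ consider the family with
\[
z_k=z(\zeta_k\cos\theta),\qquad w_k=\frac{\zeta_k\sin\theta}{Nv_*},\qquad \eta_k=\frac{\sqrt{u_k}}{Nv_*},
\]
and put $\tilde L_k=L_k(\eta_k)+2\Re\chi(\zeta_k\cos\theta)$. At $\theta=0$ the differences $\tilde L_k-\tilde L_{m+1}$ are the values of $\varphi_N$.

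At $\theta=\pi/2$ they have the joint law of the values of $\widehat\varphi_N$. Indeed, $Nv_*(X-z_0)=U\widehat\Sigma_NU'$, where $U$ and $U'$ are orthogonal in class (R). In classes (S) and (D) the matrix $U$ is unitary, and $U'$ equals $U^T$ or $JU^TJ^{-1}$, by the factorizations of Takagi and Youla. In each case $U^{-1}GU'^{-1}$ is standard Gaussian and independent of $X$.

Regard $F$ as a function of the $\tilde L_k$, with partial derivatives $F_j$. Write $\{B_k\}_j$ for the bracket formed with $\psi=F_j\cR_j$. From $\partial_zL=-Ng$ and the definition of $\chi$ we obtain
\[
\frac{d\tilde L_j}{d\theta}=2\Re\Big[\zeta_j\sin\theta\,\big(\sqrt M\xi_j-\bar\zeta_j\cos\theta\big)-\frac{\zeta_j\cos\theta}{Nv_*}\tr\cR_jG\Big].
\]
Multiply \eqref{l2} by $\sqrt M$ and use \eqref{l1}. This gives
\[
\E\big[F_j(\sqrt M\xi_j-\bar\zeta_j\cos\theta)\big]=-\frac{\cos\theta}{v_*^2}\sum_k\bar\zeta_k\{B_k\}_j+O_\prec(M^{-1/8}).
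\]
On the other hand, \eqref{gauss} gives
\[
-\frac1{Nv_*}\E[F_j\tr\cR_jG]=\frac{\sin\theta}{v_*^2}\sum_k\bar\zeta_k\{B_k\}_j .
\]
The two main terms cancel in $\frac{d}{d\theta}\E F$, which is therefore $O_\prec(M^{-1/8})$.
\end{proof}

\subsection{Asymptotic analysis}

\subsubsection{The small singular values}

Let $x_1\le\dots\le x_n$ be the entries of $\widehat\Sigma_N^2$, one for each block, and set $x_i=\infty$ for $i>n$. Define
\[
\ell(u)=\sum_{i\le n}\log(x_i+u),\qquad h(u)=\ell'(u),\qquad K(u,u')=\sum_{i\le n}\frac{x_i}{(x_i+u)(x_i+u')}.
\]

\begin{proposition}\label{hard}
We have $\E h(u)^3\le Cu^{-3/2}$ for all $u\ge1$ and all large $N$. The sequence $(x_i^{-1/2})_{i\geq1}$ converges in law in $\ell^2$ to $(s_i^{-1})_{i\geq1}$.
\end{proposition}

\begin{proof}
\emph{The equation.} Apply \eqref{l1} to the single matrix $Y=X-z_0$. We have $B_{ab}L=2(\cR^*)_{ab}$, and
\[
\sum_{a,b}B_{ab}\cR_{ba}=\eta^2(\tr H)^2+
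\begin{cases}-\tr\cR\cR^*&\text{in (R)},\\ +\eta^2\tr H^2&\text{in (S)},\\ -\eta^2\tr H^2&\text{in (D)}.\end{cases}
\]
Put $u=(Nv_*\eta)^2$. Let $\Phi$ be a function of variables $\ell(u_k)$, with partial derivatives $\Phi_k$. After division by $v_*^2$, equation \eqref{l1} becomes
\begin{equation}\label{hl}
\E\Big[\Phi\,Q(u)+2\sum_k\Phi_kK(u,u_k)\Big]=\E\Phi+O_\prec(M^{-5/16}),\qquad Q=\beta uh^2+(\beta-2)uh'-\nu h .
\end{equation}
Note that $0\le-h'\le h^2$ and $K(u,u)=h+uh'$. Hence $Q\ge uh^2-K(u,u)\ge uh^2-h$ in every class.

\emph{Moments.} Suppose that $2\le2u\le(Nv_*\eta_0)^2$, and take $\Phi=\ell(2u)-\ell(u)$. Then $uh/2\le\Phi\le uh$, where $h=h(u)$. The function $M^{-1/100}\Phi$ is tame, so \eqref{hl} holds with error $o(1)$. It gives
\[
\tfrac12u^2\,\E h^3\le\E[uh^2+uh+2h]+1 .
\]
By H\"older's inequality, $\E h^3\le Cu^{-3/2}$. For larger $u$ the same bound follows from the identity $h(u)=v/(d\,v_*\sqrt u)$, Lemma \ref{local} and the trivial bound $v\le1/\eta$.

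\emph{Subsequential limits.} We have $\#\{i:x_i\le u\}\le2uh(u)$ and $\sum_{x_i>u}(1+x_i)^{-1}\le2h(u)$. So the sequences $((1+x_i)^{-1})_i$ are tight in $\ell^1$. Consider a subsequential limit, and keep the same notation for it. The moment bound and the inequality $h(u)\le h(1)/u$ for $u\le1$ provide uniform integrability. Thus \eqref{hl} holds in the limit without an error term, for bounded smooth functions of differences of $\ell$ that have bounded derivatives.

The choice $\Phi=1$ gives $\E(uh(u))^2\le u+\E\,uK(u,u)$. The right side tends to zero with $u$, by dominated convergence. Hence $x_1>0$ almost surely in the limit.

\emph{Uniqueness.} Put
\[
\Psi(u_1,\dots,u_m)=\E\prod_{k=1}^m\prod_i(1+u_k/x_i)^{-\beta/2}.
\]
This function is symmetric, continuous on $[0,\infty)^m$ and smooth in the interior. It is classical that this exponent leads to closed differential equations \cite{K}. In \eqref{hl} take $u=u_1$ and $\Phi=\exp[-\frac\beta2\sum_{k=1}^m(\ell(u_k)-\ell(u_0))]$, with $0<u_0<\min_{k\ge1}u_k$. Then let $u_0\to0$. Since
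\[
K(u_1,u_0)\to h(u_1),\qquad K(u_1,u_k)-h(u_1)=u_k\frac{h(u_1)-h(u_k)}{u_1-u_k},
\]
we obtain
\begin{equation}\label{pde}
\frac4\beta\,u_1\partial_1^2\Psi+\frac{2\nu}\beta\,\partial_1\Psi+2\sum_{k\ge2}u_k\frac{\partial_1\Psi-\partial_k\Psi}{u_1-u_k}=\Psi .
\end{equation}
When $u_1=u_k$ the quotient is understood by continuity, and equals $\frac12(\partial_1-\partial_k)^2\Psi$.

Let $\Psi'$ come from another subsequential limit in the same class, possibly for different $X$, $\tau$ and $z_0$. We show that $\Psi=\Psi'$ by induction on $m$. Both equal $1$ for $m=0$. By the induction hypothesis they agree when some $u_k=0$. The function $\Psi-\Psi'-\varepsilon\sum u_k$ attains its maximum on $[0,\infty)^m$. If this maximum is positive, it is attained in the interior. There the gradient vanishes and the Hessian is nonpositive, so \eqref{pde} gives $\Psi-\Psi'\le2\varepsilon$ at that point. Hence the maximum is at most $2\varepsilon$. Letting $\varepsilon\to0$ gives $\Psi\le\Psi'$, and symmetry gives equality.

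The functions $\Psi$ are the joint moments of the bounded variables $\prod_i(1+u/x_i)^{-\beta/2}$, $u>0$. They therefore determine the law of $(x_i)$. The example $X=G/\sqrt N$, $z_0=0$ identifies this law with that of $(s_i^2)$.
\end{proof}

We record one consequence. Given $b>0$, let $Z_b=\int_1^\infty\big(h(u)-\frac1{2db}\big)_+du$. Then $\ell(bt)-\ell(1)\le t/2d+Z_b$, and so
\begin{equation}\label{Z}
\int_0^\infty e^{-t}\prod_{i\le n}\Big(\frac{x_i+bt}{x_i+1}\Big)^d dt\le2e^{dZ_b}.
\end{equation}
By the moment bound, the part of $Z_b$ with $u\le U$ is bounded in $L^3$, and the rest has mean $O(U^{-1/2})$. So $Z_b$ is uniformly integrable as $N\to\infty$.

\subsubsection{The infinite pencil}

Let $\ba=(a_1,a_2,\dots)$ be a nonnegative sequence that is constant on blocks. We identify it with a diagonal matrix, and first assume that it has finite support. For a matrix $T$ of indeterminates, define coefficients $\Xi_{II'}$ by
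\[
\det\big(1+\ba(T-\zeta G)\big)=\sum_{|I|=|I'|}\Xi_{II'}(\zeta)\det T_{I,I'},
\qquad\text{and put}\qquad
\mathcal E_\ba(\zeta,\omega,u)=\sum_{I,I'}u^{|I|}\,\Xi_{II'}(\zeta)\overline{\Xi_{II'}(\omega)} .
\]
If $\ba$ lists the entries of $\Sigma^{-1}$, the $\Xi_{II'}$ are the cofactors of $\Sigma-\zeta G$, of all orders, divided by $\det\Sigma$. The Cauchy--Binet formula then gives $\cD^\Sigma=\mathcal E_\ba/\mathcal E_\ba(0,0,1)$.

\begin{lemma}\label{infinite}
The map $\ba\mapsto\mathcal E_\ba$ extends to $\ba\in\ell^2$, continuously with respect to convergence in probability. For $u\ge0$ and $b=2|\zeta|^2+u$,
\begin{equation}\label{second}
\E\,\mathcal E_\ba(\zeta,\zeta,u)\le\int_0^\infty e^{-t}\prod_i(1+bta_i^2)\,dt .
\end{equation}
If all $a_i$ are positive, then almost surely every zero of $\mathcal E_\ba(\cdot,0,0)$ has multiplicity $d$.
\end{lemma}

\begin{proof}
Write $a_P=\prod_{i\in P}a_i$. Expansion in principal minors gives $\Xi=\sum_Pa_P\Xi^P$, where $\Xi^P_{II'}=\pm\det(-\zeta G)_{P\setminus I,P\setminus I'}$ if $I,I'\subset P$, and $\Xi^P_{II'}=0$ otherwise. We use the norm $\|\Xi\|^2=\sum u^{|I|}|\Xi_{II'}|^2$.

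Realize $G$ as the orthogonal projection onto $\cL$ of a complex Ginibre matrix $\widetilde G$ with entries of variance $2$. The remainder $\widetilde G-G$ is independent of $G$. In class (R) it has independent centred entries. In the other classes its law is invariant under multiplication by a phase. In either case, each minor of $G$ is the conditional expectation of the same minor of $\widetilde G$.

For $\widetilde G$ the vectors $\Xi^P$ are orthogonal in $L^2$. If $|P|=k$, their mean square norm is
\[
\sum_j\binom kj^2(k-j)!\,u^j(2|\zeta|^2)^{k-j}\le k!\,b^k .
\]
Conditional expectation is a contraction, so $\E\|\sum_Pc_P\Xi^P\|^2\le\sum_P|P|!\,b^{|P|}|c_P|^2$ holds for $G$ as well. For $c_P=a_P$ the right side is the integral in \eqref{second}.

Near any point of $\ell^2$ the product in \eqref{second} is at most a polynomial in $t$ times $e^{t/2}$. So the integral is finite and continuous on $\ell^2$. Thus $(a_P)_P$ depends continuously on $\ba$ both coordinatewise and through its weighted norm, and hence as an element of the weighted sequence space. It follows that $\Xi(\zeta)$ is continuous in $\ba$ with values in $L^2$, and $\mathcal E_\ba$ with values in $L^1$, uniformly on compact sets of $(\zeta,\omega,u)$. Cauchy's estimates give the first claim.

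For the last claim write $\mathcal E_\ba(\zeta,0,0)=p(\zeta)^d$ with $p(0)=1$. For finitely supported $\ba$, the function $p$ is a determinant or a Pfaffian. In general it is a locally uniform limit of such functions, almost surely along a subsequence of truncations. The first $k$ diagonal blocks of $G$ are scalars $y_1,\dots,y_k$, and $p$ is affine in each of them. The coefficient of $y_1\cdots y_k$ is a nonzero multiple of $\zeta^kp^{(k)}(\zeta)$, where $p^{(k)}$ is formed with the first $k$ blocks of $\ba$ set to zero. Fix $r>0$. By continuity at $\ba=0$, the probability that $p^{(k)}$ has no zero in $|\zeta|<r$ tends to one as $k\to\infty$.

On this event, condition on all entries of $G$ other than $y=(y_1,\dots,y_k)$. View $p$ as a holomorphic function of $(\zeta,y)$ with $|\zeta|<r$. We claim that it does not vanish to second order on any germ of a hypersurface. Such a germ cannot be $\{\zeta=\text{const}\}$, because the top coefficient is nonzero for $\zeta\ne0$, and $p=1$ for $\zeta=0$. So some direction $y_i$ is transversal to the germ on an open subset. Since $p$ is affine in $y_i$, it would vanish on all lines in that direction through this subset. These lines fill an open set, which is impossible.

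Consequently, the local Weierstrass polynomials of $p$ in the variable $\zeta$ have no repeated factor. Their discriminants are nonzero holomorphic functions of $y$, so they vanish only on null subsets of $\mathbb C^k$ and of $\mathbb R^k$. Hence the zeros of $p$ in $|\zeta|<r$ are almost surely simple.
\end{proof}

\subsubsection{Convergence of the ratio of determinants}

\begin{proof}[Proof of Theorem \ref{det}]
Let $\ba$ list the numbers $s_i^{-1}$, each $d$ times, and put $\cD=\mathcal E_\ba/\mathcal E_\ba(0,0,1)$. Proposition \ref{hard} and Lemma \ref{infinite} give all the claims about $\cD^{\Sigma_n}$ and $\cD$. They also show that $\cD^{\widehat\Sigma_N}\to\cD$ in law.

We next show that $\cD_N$ is tight. By \eqref{second} and \eqref{Z}, $\E[e^{\widehat\varphi_N(\zeta,u)}\,|\,X]\le2e^{dZ_b}$ whenever $2|\zeta|^2+u\le b$. For singular $\widehat\Sigma_N$ this follows by continuity. So $\E\log(1+e^{\widehat\varphi_N})$ is bounded, locally uniformly in $\zeta$. Proposition \ref{pencil}, with $F(x)=\log(1+e^x)$, transfers the bound to $\varphi_N$. The function $\varphi_N(\cdot,u)$ is subharmonic, so the submean inequality gives $\E\sup_{|\zeta|\le r}\varphi_N(\zeta,r)_+\le C_r$. By the Cauchy--Binet formula and the Cauchy--Schwarz inequality,
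\[
|\cD_N(\zeta,\omega,u)|^2\le\cD_N(\zeta,\zeta,r)\,\cD_N(\omega,\omega,r)\qquad\text{for }|u|\le r .
\]
Tightness now follows from Montel's theorem.

By Proposition \ref{pencil}, every subsequential limit has the same finite-dimensional distributions as $\cD$ on the set $\{\omega=\zeta,\ u>0\}$. An entire function of $(\zeta,\bar\omega,u)$ is determined by its values on a countable dense subset of this set. So every subsequential limit has the law of $\cD$.
\end{proof}

\subsection{The law of one condition number}

\begin{proof}[Proof of Corollary \ref{jdf}]
Let $G_1$ and $G_2$ now denote independent standard Gaussian matrices of size $N$. The pencil $\sqrt NG_1-\zeta G_2$ corresponds to $\cD^{\widehat\Sigma_N}$ for $X=G_1/\sqrt N$ and $z_0=0$. Its configuration therefore converges in law to $\cZ$. We compute its mean measure exactly.

The law of $(G_1,G_2)$ is invariant under $SU(2)$ in classes (S) and (D), and under $SO(2)$ in class (R). In the complex classes the $n$ zeros therefore have density $nN/\pi(N+|\zeta|^2)^2$, which tends to $1/\pi d$. In class (R) the expected number of real zeros is $\sqrt\pi\,\Gamma(\frac{N+1}2)/\Gamma(\frac N2)\sim\sqrt{\pi N/2}$ \cite{EKS}. They follow the Cauchy law of scale $\sqrt N$, so their density tends to $1/\sqrt{2\pi}$.

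For fixed $\zeta$, taken real in class (R), the matrices
\[
G'=\frac{\sqrt NG_1-\zeta G_2}{\sqrt{N+|\zeta|^2}},\qquad G''=\frac{\bar\zeta G_1+\sqrt NG_2}{\sqrt{N+|\zeta|^2}}
\]
are independent standard Gaussians. Suppose that $G'$ has corank $d$. The compression of $G''$ to the left and right kernels of $G'$ is a scalar $y$, which is independent of $G'$ and distributed as a diagonal entry of $G$. So $y$ is real with variance $1$ in (R), complex with variance $2$ in (S), and complex with variance $1$ in (D). The compression of $G_2$ is $(1+|\zeta|^2/N)^{-1/2}y$. Hence the diagonal mark of the zero at $\zeta$ is $(1+|\zeta|^2/N)|y|^{-2}$.

The $\zeta$-derivative of the determinant, or of the Pfaffian in class (D), is $y$ times a function of $G'$ and $\zeta$. The Kac--Rice formula therefore weights the law of $y$ by $|y|$ in class (R), and by $|y|^2$ otherwise. Under these weights $|y|^{-2}$ has density $e^{-1/2t}/2t^2$, $e^{-1/2t}/4t^3$ and $e^{-1/t}/t^3$ respectively. Multiplying by the limiting density of zeros gives $\cP$.

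To pass to the limit we need the number $\mathcal N$ of zeros in $|\zeta|\le r$ to be uniformly integrable. Jensen's formula on the circle of radius $er$, together with \eqref{second} and \eqref{Z}, gives
\[
\E[e^{\mathcal N}\,|\,G_1]\le2\exp\big[dZ_b+d(\ell(1)-\ell(0))\big],\qquad b=2e^2r^2 .
\]
So it suffices that the exponent be uniformly integrable. We know this for $Z_b$. The function $(1+x)\log(1+1/x)$ is decreasing, so $\ell(1)-\ell(0)\le h(1)(1+x_1)\log(1+1/x_1)$. Finally, $\mathbb P(x_1\le t)\le C\sqrt t$. In class (R) this is the bound of \cite{SST} for the least singular value of a Gaussian matrix. In the other classes a shift of variables in \eqref{laguerre} gives $\mathbb P(x_1>t)=e^{-t/2}$. Since $h(1)$ is bounded in $L^3$, the difference $\ell(1)-\ell(0)$ is bounded in $L^2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{global}]
Call the measure $\mu_N$ and the proposed limit $\mu$. Let $\phi\ge0$ be continuous with compact support. Parametrize $z_0$ by $\mathsf g=g_*(z_0)$; then $d^2z_0=\gamma\,d^2\mathsf g$. A given eigenvalue has local coordinate $|\zeta|<1$ for a set of $\mathsf g$ of area $\pi/N$. Hence
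\[
\mu_N(\phi)=\frac d\pi\int d^2\mathsf g\ \E\sum_{i:\,|\lambda_i-z_0|<\sqrt{\gamma/N}}\phi\big(g_*(\lambda_i),\kappa_i^2/M\big).
\]
For each $|\mathsf g|<1$, Theorem \ref{main} and Corollary \ref{jdf} apply, and $g_*(\lambda_i)=\mathsf g+O(M^{-1/2})$ in the sum. Fatou's lemma gives $\liminf\mu_N(\phi)\ge\mu(\phi)$. The measure $\mu$ has mass one and each $\mu_N$ has mass at most one, so $\mu_N\to\mu$ weakly.
\end{proof}

\begin{appendices}
\section{Proof of Lemma \ref{local}}\label{app}

For fixed $\tau$, a much sharper local elliptic law is proved in \cite{AK}. We need a version that is uniform as $\tau\to1$ and covers all three classes. Write $z=x+iy$ and $\Lambda=(N\eta)^{-1/2}$, and let $N^{-1+\varepsilon}\le\eta\le1$. All quantities below are Lipschitz in $\eta$ with a polynomial constant. So bounds that hold with overwhelming probability hold simultaneously for all such $\eta$. The term $wG$ changes covariances by only $O(N^{-2})$.

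\emph{Step 1: boundedness.} Let $\cG_{[\alpha]}$ be the $2d\times2d$ submatrix of $\cG$ that belongs to the block $\alpha$. Schur's formula expresses $\cG_{[\alpha]}^{-1}$ through quadratic forms in the block pairs that involve $\alpha$. The coefficients come from the resolvent $\cG^{(\alpha)}$ of the corresponding minor, which is independent of these pairs. By Burkholder's inequality, the forms differ from their conditional means by $N^{-1}\|\cG^{(\alpha)}\|_{HS}$ times a factor $O_\prec(1)$. Removing a block changes $v$ and $g$ by $O(\Lambda^2)$, since it changes the resolvent by a matrix of bounded rank and norm $O(1/\eta)$. Using \eqref{cov} and \eqref{abs}, we obtain
\[
\cG_{[\alpha]}^{-1}=-\begin{pmatrix}i(\eta+v)&z+\tau g\\ \bar z+\tau\bar g&i(\eta+v)\end{pmatrix}\otimes1_d+\sqrt{1+v}\;O_\prec(\Lambda).
\]
All singular values of the main term equal $\sqrt q$, where $q=(\eta+v)^2+|z+\tau g|^2$. As long as $q\ge1/2$, we have $\|\cG_{[\alpha]}\|\le2$ with overwhelming probability. Inverting and averaging over $\alpha$ then gives, up to errors $O_\prec(\Lambda)$,
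\begin{equation}\label{dyson}
(q-1)v=\eta,\qquad (q+\tau)\Re g=-x,\qquad (q-\tau)\Im g=y,\qquad q(v^2+|g|^2)=1 .
\end{equation}
If $q\in[\frac12,\frac34]$, the first equation forces $v=o(1)$. The others then give
\[
(q^2-\tau^2)^2-q\big[x^2(q-\tau)^2+y^2(q+\tau)^2\big]=o(1).
\]
A monic quartic cannot be $o(1)$ on the whole interval $[\frac12,\frac34]$, so some value of $q$ in this interval is excluded. Now $q$ is continuous in $\eta$, and $q\ge1$ at $\eta=1$. Therefore $q\ge1/2$ throughout, and in particular $v\le2$.

The function $\eta\Im\cG_{pp}(\eta)$ is increasing and $\varepsilon$ is arbitrary. Hence $\Im\cG_{pp}\prec1$ for all $\eta\ge c/N$. By \eqref{abs}, $|\cG|_{pp}\prec1$, and the Cauchy--Schwarz inequality bounds all entries of $\cG$ and $|\cG|$. Rescaling a block pair changes $O(1)$ entries of $\cH$ by $O_\prec(N^{-1/2})$, so the resolvent expansion preserves the bound on $\cG$.

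\emph{Step 2: the imaginary part of $g$.} The third equation in \eqref{dyson} is too weak when $q-\tau$ is small, so we improve it. Let $V=\frac1{2i}[(X-wG)-(X-wG)^*]$. From $g=\av{HY^*}$ we get the exact identity
\[
\Delta:=\frac{yv-(\eta+(1-\tau)v)\Im g}{\eta+\gamma}=\frac{\av{V\eta H}-(1-\tau)v\Im g}{\eta+\gamma}.
\]
Since $|y|\le C\gamma$, the first expression is a polynomial in $v$ and $\Im g$ with bounded coefficients. By \eqref{abs}, its derivatives in the entries of $X-wG$ are $O_\prec(\Lambda^2)$.

For an integer $m\geq1$, expand $\E[V_{ab}\,\eta H_{ba}\Delta^{2m-1}]$ to first order in the block pair of $X-wG$ that contains the entry $(a,b)$. Then sum over $a,b$ and divide by $N$. For $a\not\sim b$ we have $\E|V_{ab}|^2\le C\gamma/N$. So the remainders, the terms with $a\sim b$ and the covariances due to $wG$ contribute
\[
O_\prec\big(\sqrt{\gamma/N}+N^{-1}\big)\,\E(|\Delta|+\Lambda)^{2m-1}.
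\]
As in Lemma \ref{ibp}, the main term is
\[
\frac{1-\tau}{2iN^2}\sum_{a,b}\E\,(B-A)_{ab}\big[\eta H_{ba}\Delta^{2m-1}\big].
\]
Each derivative has a part $\cK$ and a part $\cK^\flat$. The part $\cK$, acting on $\eta H$, gives $\E[(1-\tau)v\Im g\,\Delta^{2m-1}]$. The part $\cK^\flat$ gives $\Delta^{2m-1}$ times $O(\gamma N^{-2})$ times traces that contain two resolvents; this factor is $O_\prec(\gamma\Lambda^2)$. The derivative of $\Delta^{2m-1}$ gives $\Delta^{2m-2}$ times $O(\gamma N^{-3})$ times traces that contain three resolvents; this factor is $O_\prec(\gamma\Lambda^4)$. Since $\sqrt{\gamma/N}\le(\eta+\gamma)\Lambda$, we arrive at
\[
\E\Delta^{2m}\prec\Lambda\,\E(|\Delta|+\Lambda)^{2m-1}.
\]
Thus $\Delta\prec\Lambda$.

\emph{Step 3: conclusion.} Suppose that $v\ge v_*^2/8$, and put $q'=1+\eta/v$. By \eqref{dyson} and Step 2, up to errors $O_\prec(\Lambda)$,
\[
\Re g=-\frac x{q'+\tau},\qquad \Im g=\frac y{q'-\tau},\qquad v(v+\eta)=1-q'|g|^2 .
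\]
The functions $q'/(q'\pm\tau)^2$ decrease for $q'\ge1$. Therefore $v(v+\eta)\ge1-|g_*(z)|^2-o(1)$, which improves our assumption to $v\ge v_*^2/4$. At $\eta=1$, Jensen's inequality gives $v\ge(1+\av{Y^*Y})^{-1}\ge1/7$ with overwhelming probability. By continuity, $v\ge v_*^2/4$ for all $\eta$ under consideration. Hence $q'=1+O(\eta)$, and the formulas for $\Re g$ and $\Im g$ give $g-g_*(z)\prec\eta/\gamma+\Lambda$. \qed
\end{appendices}

\end{document}
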